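# Simply connected coboundary expanders of bounded degree, in every dimension and over every group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct arbitrarily large $(d-1)$-connected $d$-dimensional simplicial complexes of bounded degree that are coboundary expanders over all coefficient groups at once, with a single constant. This answers Gromov's question on bounded-degree coboundary expanders in a group-independent form.

## 1. Introduction

Let $Y$ be a finite pure $d$-dimensional simplicial complex and $G$ a group. The norm $\|f\|$ of a $G$-valued $k$-cochain is the probability that $f$ is nontrivial on a random $k$-face of a uniformly random $d$-face. Put
$$h^k(Y;G)=\min_{f\notin B^k}\frac{\|\delta f\|}{\operatorname{dist}(f,B^k)},$$
where $B^k$ is the set of coboundaries and $B^0$ is the set of constants. For $k\le1$ the group may be non-abelian, with $\delta g(u,v)=g(u)g(v)^{-1}$ and $\delta f(u,v,w)=f(u,v)f(v,w)f(w,u)$.

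This notion is due to Linial–Meshulam [LM] and Gromov [Gr]. Gromov asked, for $G=\mathbb F_2$, whether there are arbitrarily large complexes of bounded vertex degree with $h^k$ bounded below for all $k<d$.

### Previous results

The weaker notion of *cosystolic* expansion allows nonzero cohomology. It was obtained in bounded degree by Kaufman–Kazhdan–Lubotzky [KKL] and Evra–Kaufman [EK], and over arbitrary groups by Kaufman–Mass [KM]. See [DD, OV] for better constants and further examples.

For *coboundary* expansion in bounded degree, the known results are these.

- Chapman and Lubotzky [CL] solved the case $d=2$, $G=\mathbb F_2$, and recorded $d\ge3$ as open.
- Lower bounds on $h^1(Y;G)$ for a prescribed finite group are proved in [DDL, BLM, KOW]. The complexes and their degree depend on $G$.
- The recent results of [DOV] over $\mathrm{Sym}(m)$ likewise require $m$ to be below the characteristic of the defining field.

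All these complexes have nontrivial finite covers, so $h^1(Y;\mathrm{Sym}(m))=0$ for large $m$. The coboundary expanders of [LLR] and [HR] have unbounded vertex degree.

### The new result

**Theorem.** *For every $d\ge2$ there is a constant $C$ with the following property. For every $n\ge 1$ there is a pure $d$-dimensional simplicial complex $Y$ such that:*

1. *$Y$ has between $n$ and $Cn$ vertices, each in at most $C$ simplices;*
2. *$Y$ is $(d-1)$-connected;*
3. *$h^k(Y;G)\ge1/C$ for every abelian group $G$ and every $0\le k<d$;*
4. *$h^k(Y;G)\ge1/C$ for every group $G$ and $k=0,1$.*

To my knowledge this is new for every $d$, including $d=2$. The case $G=\mathbb F_2$ answers Gromov's original question. That special case may have been announced independently in 2026; I have no reference for this, and claim no priority for it. The constant $C$ is not explicit, and I do not claim that the links are strong spectral expanders.

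### Method

Following [KM], we prove a statement about small *sets* that mentions no coefficients. Their statement is that many simplices have exactly one face in the set. Geometrically, such a face can be pushed across the simplex and off the set.

Our basic property, *evasion*, resembles this: the skeleton can be pushed off every small set. We prove it by a random homotopy, the local lemma and a second-moment count that resembles [KM, Lemma 4.7]. Evasion survives gluing and passage to homotopy fibres. We glue three arithmetic manifolds to make $\pi_1$ finite, and then take a homotopy fibre to kill the remaining homotopy groups.

Obtaining expanders by rescaling a fixed manifold comes from warped cones [Vi]. The use of several commuting expanders is inspired by [DLV].

## 2. Evasion

Fix $d\ge 2$. A *complex* is a finite regular cell complex whose cells are simplices or products of two simplices. We write $|X|$ for the number of cells, $|X\setminus A|$ for the number of cells outside a subcomplex $A$, and $X^{(d)}$ for the $d$-skeleton. All families in this section have bounded degree. Constants in $O(\cdot)$ and $\asymp$ are uniform over the family.

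A triple of spaces $X\supset A\supset B$ is **compressible** if every map $(Z,Z_0)\to(X,B)$ from a CW pair with $\dim Z\le d$ is homotopic rel $Z_0$ to a map into $A$.

By homotopy extension, it suffices to find a homotopy through maps $(Z,Z_0)\to(X,A)$. For complexes, by cellular approximation, it suffices to treat the inclusion of $(X^{(d)},B^{(d)})$.

**Definition.** A family of complexes is **evasive** if there are $\mu,C>0$ such that, for each member $X$, every subcomplex $A$ with $|X\setminus A|\le\mu|X|$ contains a subcomplex $B$ for which
$$|X\setminus B|\le C|X\setminus A|\qquad\text{and}\qquad (X,A,B)\text{ is compressible.}$$

**Pullback principle.** Suppose that maps $\pi:X'\to X$ have the following properties:

- preimages of subcomplexes are subcomplexes;
- the preimage of each open cell consists of between $1$ and $O(1)$ open cells;
- compressible triples of subcomplexes pull back to compressible triples.

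Then evasion passes from $X$ to $X'$. Indeed, given $A'\subset X'$, let $A$ be the largest subcomplex with $\pi^{-1}A\subset A'$. Then $|X\setminus A|=O(|X'\setminus A'|)$, and we take $B'=\pi^{-1}B$. In particular, barycentric subdivision preserves evasion.

**Lemma 1.** *Let $X$ range over an evasive family of $(d-1)$-connected simplicial complexes whose maximal simplices have dimension at least $d$. Then $Y=X^{(d)}$ is pure and satisfies (2)–(4) with a uniform constant.*

*Proof.* Purity and (2) are clear. Every simplex of $Y$ has weight $\asymp1/|X|$.

Let $f$ be a $k$-cochain such that $\delta f$ is nontrivial on exactly $b$ simplices. Delete from $X$ all simplices containing one of these. The result is a subcomplex $A$ on which $f$ is a cocycle, with $|X\setminus A|=O(b)$.

If $|X\setminus A|>\mu|X|$, then $\|\delta f\|$ is bounded below and we are done. Otherwise, evasion and cellular approximation give a cellular map $F:Y\to A^{(d)}$ that is the identity on $B^{(d)}$, where $|X\setminus B|=O(b)$.

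The pullback $F^*f$ is a cocycle on $Y$. In the non-abelian case with $k=1$, its value on an edge is the holonomy of $f|_A$ along the image path. It is a coboundary because $Y$ is $(d-1)$-connected, and it agrees with $f$ on $B$. Hence $\operatorname{dist}(f,B^k)=O(\|\delta f\|)$, with a constant independent of $G$. ∎

**Lemma 2 (gluing).** *Let $X=X_1\cup X_2$ and $X_0=X_1\cap X_2$. If the three families $X_i$ are evasive and $|X_0|\asymp|X_1|\asymp|X_2|$, then the family $X$ is evasive.*

*Proof.* Let $s=|X\setminus A|$ be a sufficiently small fraction of $|X|$. For $i=1,2$, apply evasion in $X_i$ to $A\cap X_i$, obtaining $B_i$. Apply evasion in $X_0$ to $B_1\cap B_2$, obtaining $B_0$. Let $B$ be the largest subcomplex with $B\cap X_i\subset B_i$ for $i=0,1,2$. Then $B\subset A$ and $|X\setminus B|=O(s)$.

Deform $X_0^{(d)}$ inside $X_0$ into $B_1\cap B_2$, rel $B^{(d)}\cap X_0$. For $i=1,2$, extend this homotopy to $X_i^{(d)}$, with values in $X_i$ and stationary on $B^{(d)}\cap X_i$.

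The resulting map sends $X_0^{(d)}\cup(B^{(d)}\cap X_i)$ into $B_i$. We can therefore deform it into $A\cap X_i$ rel this subcomplex. The deformations for $i=1,2$ agree on $X_0^{(d)}$, so together they deform $X^{(d)}$ into $A$ rel $B^{(d)}$. ∎

**Lemma 3 (homotopy fibre).** *Let $T$ be a fixed finite connected simplicial complex with finite fundamental group. Let $X$ range over an evasive family of simplicial complexes, each with a simplicial homotopy equivalence $a:X\to T$. Then there is a bounded-degree evasive family of $d$-connected complexes $\widehat X$ with $|\widehat X|\asymp|X|$, all of whose maximal cells have dimension at least $d$.*

*Proof.* Let $\mathrm{ev}:E\to T$ be the based path fibration. For a simplex $\sigma$ of $T$, let $E_\sigma$ be the preimage of its open star. Then $E_\sigma\simeq\Omega T$, and $E_\tau\subset E_\sigma$ when $\tau\supset\sigma$.

*Finite models.* The universal cover of $T$ is a finite complex, so its homotopy groups are finitely generated by Serre's theorem. Thus $\Omega T$ has finitely many components, each a simple space with finitely generated homotopy groups. It therefore has a CW model with finite skeleta [MP, Theorem 4.5.2].

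It follows that any map from a compact polyhedron $P'$ to $E_\sigma$ extends to a $(d+2)$-connected map from a larger compact polyhedron. To see this, factor the map up to homotopy as a PL map $j:P'\to\Xi$ followed by a $(d+2)$-connected map $\Xi\to E_\sigma$, with $\Xi$ a finite complex. Embed $P'$ in $\Xi\times[0,1]^N$, $N\ge d$, using $j$ as the first coordinate. Then apply homotopy extension.

Do this by descending induction on $\dim\sigma$, starting each time from $P'=\bigcup_{\tau\supsetneq\sigma}P_\tau$ and calling the enlarged polyhedron $P_\sigma$. After triangulating, we have a finite simplicial complex $P=\bigcup_\sigma P_\sigma$ and a map $\chi:P\to E$ such that:

- $P_\tau\subset P_\sigma$ whenever $\tau\supset\sigma$;
- $\chi:P_\sigma\to E_\sigma$ is $(d+2)$-connected;
- the maximal simplices of each $P_\sigma$ have dimension at least $d$.

These data depend only on $T$. With $\tau$ ranging over the closed simplices of $X$, define
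$$\widehat X=\bigcup_\tau\tau\times P_{a(\tau)},\qquad \mathcal E=\bigcup_\tau\tau\times E_{a(\tau)},\qquad \mathcal E'=\{(x,\gamma):a(x)=\mathrm{ev}(\gamma)\}.$$
The complex $\widehat X\subset X\times P$ has bounded degree and the required size and cell dimensions. There are maps $\widehat X\to\mathcal E\hookleftarrow\mathcal E'$ over $X$.

*Both maps are $(d+2)$-connected over every subcomplex $A\subset X$.* Consider the open star of a simplex $\tau$ in $A$. Moving $x$ linearly to the barycentre of $\tau$ deformation retracts the parts of $\widehat X$ and $\mathcal E$ over this star onto $P_{a(\tau)}$ and $E_{a(\tau)}$. The part of the fibration $\mathcal E'$ over the star is equivalent to its fibre at the barycentre, whose inclusion in $E_{a(\tau)}$ is an equivalence.

So the assertion holds over each open star. Nonempty intersections of open stars are open stars. The assertion follows because a map that is $m$-connected over all intersections of members of a finite open cover is $m$-connected [tD, §6.7].

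*Conclusion.* Since $a$ is a homotopy equivalence, $\mathcal E'$ is weakly contractible. Hence $\widehat X$ is $d$-connected.

Compressible triples in $X$ pull back to compressible triples in $\mathcal E'$ by homotopy lifting. A map of triples that is $(d+2)$-connected on each of the three spaces induces bijections on homotopy classes of maps from CW pairs of dimension at most $d$. It therefore preserves and reflects compressibility. So compressible triples in $X$ pull back to compressible triples in $\widehat X$, and the pullback principle applies. ∎

It remains to construct an evasive family with a *fixed* homotopy type and finite fundamental group.

## 3. Three arithmetic manifolds

Let $K=\mathbb Q(2^{1/(2d+5)})$, with ring of integers $\mathcal O$. This field has one real place and $d+2$ complex places.

Let $\mathbf H$ be an absolutely almost simple $K$-group of absolute rank at least $2$ that is compact at the real place. Write $H$ for its group of complex points, and let $\Gamma$ be an arithmetic subgroup. We use four published facts.

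- **(F1)** $\Gamma$ is a cocompact irreducible lattice in $H^{d+2}$ [PlR, Ch. 4].
- **(F2)** Every infinite normal subgroup of $\Gamma$ has finite index [Ma, Ch. IV].
- **(F3)** Let $\nu$ be a symmetric absolutely continuous probability measure on one factor $H$, whose support is a neighbourhood of the identity. Convolution with $\nu$ has norm less than $1$ on the mean-zero functions in $L^2(\Gamma\backslash H^{d+2})$. This follows from Moore's ergodicity theorem and property (T) for $H$; see [BHV, §1.6 and Appendix G.4].
- **(F4)** If $\mathbf H$ is the spin group of a form in at least $8$ variables, then the profinite completion of $\mathbf H(\mathcal O)$ maps onto $\prod_{v\text{ finite}}\mathbf H(\mathcal O_v)$ with finite kernel. Surjectivity is strong approximation [PlR, Ch. 7]. The kernel is central by Kneser [Kn], hence finite [PrR, Theorem 2].

### The groups

Let $L$ be the root lattice $E_8\oplus A_1$, with quadratic form $q(x)=(x,x)/2$. Fix a root $e\in E_8$ and let $W=e^\perp\subset L$, which has rank $8$. Define
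$$z(x)=-x+(x,e)e.$$
Thus $z\in\mathrm{SO}(L)$ fixes $e$ and acts as $-1$ on $W$.

Consider the $K$-groups
$$\mathbf H_1=\mathrm{SU}\big(W\otimes K(\sqrt{-1})\big)\ \supset\ \mathbf H_0=\mathrm{SO}(W\otimes K)\ \subset\ \mathbf H_2=\mathrm{SO}(L\otimes K),$$
where the Hermitian form extends the form on $W$. All three are compact at the real place. At each complex place the diagram becomes
$$H_1=\mathrm{SL}_8(\mathbb C)\supset H_0=\mathrm{SO}_8(\mathbb C)\subset H_2=\mathrm{SO}_9(\mathbb C).$$
The element $z$ is central in $H_0$ and $H_1$, but not in $H_2$.

**Lemma 4.** *There is an arithmetic subgroup $\Gamma_2<\mathbf H_2(K)$ that contains $z$ and is normally generated by $z$.*

*Proof.* The involution $z$ acts on $\mathrm{Spin}(L)$ by conjugation. For a group $J$ on which $z$ acts, let $[J,z]$ be the subgroup generated by the elements $g^{-1}z(g)$. It is normal and $z$-invariant.

Over each $\mathbb Z_p$, the form $q$ is the sum of four hyperbolic planes and $x^2$. So for each finite place $v$, the group $J_v=\mathrm{Spin}(L)(\mathcal O_v)$ is the simply connected Chevalley group of type $B_4$ over $\mathcal O_v$. It is perfect, and it is an extension of the quasisimple group $\mathrm{Spin}_9(\mathbb F_v)$ by a pro-$p$ group. Hence it has a unique maximal closed normal subgroup, with simple quotient $\Omega_9(\mathbb F_v)$.

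The reduction of $z$ is a nontrivial element of the adjoint group $\mathrm{SO}_9(\mathbb F_v)$. For $v\mid2$ this holds because $(x,e)=1$ for some $x\in E_8$. So $z$ acts nontrivially on the simple quotient, and $[J_v,z]$ is dense in $J_v$. Consequently $[J,z]$ is dense in $J=\prod_vJ_v$.

Set $\Lambda_0=\mathrm{Spin}(L)(\mathcal O)$ and $\Lambda_{j+1}=[\Lambda_j,z]$. By induction, each $\Lambda_j$ is dense in $J$, hence infinite, and has finite index in $\Lambda_0$ by (F2). Its closure in the profinite completion of $\Lambda_0$ maps onto $J$. Its index is therefore at most the order of the kernel in (F4).

So the chain stabilizes, and $\Lambda_j=[\Lambda_j,z]$ for some $j$. Let $\Gamma_2$ be generated by $z$ and the image of this $\Lambda_j$. The image of each $g^{-1}z(g)$ is a product of two $\Gamma_2$-conjugates of $z$, which proves the lemma. ∎

Let $\Gamma_1<\mathbf H_1(K)$ consist of the elements that preserve $W\otimes\mathcal O[\sqrt{-1}]$ and are congruent to $\pm1$ modulo $3$. By Minkowski's lemma, its only torsion elements are $\pm1$. Let
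$$\Gamma_0=\mathbf H_0(K)\cap\Gamma_1\cap\Gamma_2 .$$
This is an arithmetic subgroup of $\mathbf H_0$ containing $z$.

### The manifolds

The group $H_i$ acts transitively on $N_i$, where
$$N_0=\{w\in W_{\mathbb C}:q(w)=-1\},\qquad N_1=\mathbb P(W_{\mathbb C}),\qquad N_2=\{q=0\}\subset\mathbb P(L_{\mathbb C}).$$
All three have real dimension $14$. The maps
$$\psi_1(w)=[w],\qquad \psi_2(w)=[w+e]$$
are $H_0$-equivariant local diffeomorphisms $N_0\to N_i$.

Fix $w_0\in N_0$. Let $S<H_1$ be the circle acting by $u^{-7}$ on $w_0$ and by $u$ on $w_0^\perp$, where $|u|=1$. It fixes $[w_0]$ and contains $-1$. Put
$$Q_0=H_0,\qquad Q_1=H_1/S,\qquad Q_2=H_2.$$
The orbit maps of $w_0$, $\psi_1(w_0)$ and $\psi_2(w_0)$ are equivariant submersions $Q_i\to N_i$.

Let $D_i$ be the symmetric space of $H_i$. Choosing nested maximal compact subgroups gives $H_0$-equivariant maps $D_0\to D_i$. Define
$$\widetilde M_i=Q_i\times D_i^{\,d+1},\qquad M_i=\Gamma_i\backslash\widetilde M_i,$$
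where $\Gamma_i$ acts on the $d+2$ factors through the $d+2$ complex places.

The actions are proper and cocompact by (F1). They are free for $i=0,2$. For $i=1$, the subgroup $\pm1$ acts trivially and the torsion-free quotient acts freely. So the $M_i$ are closed connected manifolds. The inclusions of groups induce smooth maps
$$M_1\xleftarrow{\ \varphi_1\ }M_0\xrightarrow{\ \varphi_2\ }M_2,$$
whose lifts $\widetilde M_0\to\widetilde M_i$ cover the maps $\psi_i$.

**Lemma 5.** *The pushout of $\pi_1M_1\leftarrow\pi_1M_0\to\pi_1M_2$ is finite.*

*Proof.* Since $Q_1$ is simply connected, $\pi_1M_1=\Gamma_1/\{\pm1\}$. For $i=0,2$, the group $\pi_1M_i$ is the preimage $\widetilde\Gamma_i$ of $\Gamma_i$ in the spin double cover of $H_i$. The map $\widetilde\Gamma_0\to\widetilde\Gamma_2$ comes from $\mathrm{Spin}_8\subset\mathrm{Spin}_9$. The other map is $\widetilde\Gamma_0\to\Gamma_0\to\Gamma_1/\{\pm1\}$.

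Both lifts of $z$ to $\widetilde\Gamma_0$ die in $\pi_1M_1$. By Lemma 4, their images normally generate $\widetilde\Gamma_2$. The pushout is therefore the quotient of $\Gamma_1/\{\pm1\}$ by the normal closure of the infinite group $\Gamma_0/\{\pm1\}$. It is finite by (F2). ∎

## 4. Stretching and discretizing

Choose an $H_i^{d+2}$-invariant product metric $g$ on $\widetilde M_i$. For a vector tangent to $Q_i$, let $\eta$ be the squared length of its component orthogonal to the fibre of $Q_i\to N_i$. For $t\ge1$ put
$$g_t=g+t^2\eta .$$
This is again an invariant product metric, unchanged on the factors $D_i$. Its volume form is a constant multiple of that of $g$. From now on, all constants are independent of $t$.

**Lemma 6.**

(a) *The manifolds $(M_i,g_t)$ have uniformly bounded curvature, injectivity and convexity radii bounded below, and volume $\asymp t^{14}$.*

(b) *The maps $\varphi_i$ are $\kappa$-Lipschitz for a constant $\kappa\ge1$. The preimage of a unit ball is covered by $O(1)$ unit balls.*

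*Proof.* The fibres of $\widetilde M_i\to N_i$ descend to a foliation of $M_i$ of codimension $14$. Take a finite atlas of foliation boxes $(x,y)$, each relatively compact in a larger box, with $y$ the transverse coordinate. In such a box, $\eta=\sum\eta_{ab}(x,y)\,dy_a\,dy_b$ with $(\eta_{ab})$ positive definite.

In the coordinates $(x,ty)$, the metric $g_t$ is uniformly comparable to the Euclidean metric, and the derivatives of each order of its coefficients are uniformly bounded. Every point lies a definite distance from the boundary of some box. This gives (a).

Since $\psi_i$ is a local diffeomorphism, we can cover $M_0$ by finitely many boxes on which $\varphi_i$ has the form $(x,y)\mapsto(\varphi'(x,y),y)$. Its derivative in the rescaled coordinates is bounded.

If two points of one box map into a ball of small fixed radius, their $ty$-coordinates differ by $O(1)$. Their $x$-coordinates always differ by $O(1)$. So the two points are at distance $O(1)$. Together with (a), this gives (b). ∎

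For small $r>0$, choose a maximal $r/2$-separated set $V$ in $(M_0,g_t)$. Let $X_0(t,r)$ be the nerve of the cover by open $r$-balls centred at $V$.

For $i=1,2$, cover $(M_i,g_t)$ by the following open balls of radius $\kappa r$:

- one ball centred at $\varphi_i(v)$ for each $v\in V$;
- one ball centred at each point of a maximal $\kappa r/2$-separated set.

Let $X_i(t,r)$ be the nerve of this indexed cover. It contains $X_0(t,r)$ as a subcomplex. Glue the cell complexes $X_1(t,r)$ and $X_2(t,r)$ along $X_0(t,r)$ to obtain $X(t,r)$.

Fix $\rho>0$ with $10\kappa\rho$ below all the convexity radii, and put
$$T=X(1,\rho),\qquad X^t=X(t,\rho/2),\qquad X_i^t=X_i(t,\rho/2).$$
By Lemma 6, each ball of bounded radius contains $O(1)$ centres, counted with multiplicity. So these complexes have bounded degree, and $|X_i^t|\asymp t^{14}$ for $i=0,1,2$.

**Lemma 7.** *The group $\pi_1T$ is finite. There is a homotopy equivalence $a:X^t\to T$ that is simplicial on each of the three pieces.*

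*Proof.* Nonempty intersections of the balls are convex. By the nerve theorem, partitions of unity give homotopy equivalences $M_i\to X_i(t,r)$. Under them, the inclusion $X_0(t,r)\subset X_i(t,r)$ corresponds to $\varphi_i$, up to a straight-line homotopy in the nerve. Lemma 5 and van Kampen's theorem give the first claim.

Send each vertex $v$ of $X_0^t$ to a vertex $a(v)$ of $X_0(1,\rho)$ within $g_1$-distance $\rho/2$. Send each remaining vertex of $X_i^t$ to a centre of the cover defining $X_i(1,\rho)$ within $g_1$-distance $\kappa\rho/2$.

We have $g_t\ge g_1$, and $\varphi_i$ is $\kappa$-Lipschitz. So in each of the three manifolds, the ball indexed by a vertex lies in the ball indexed by its image. Thus $a$ restricts on each piece to a refinement map between nerves of good covers, which is a homotopy equivalence. By the gluing theorem for homotopy equivalences, so is $a$. ∎

## 5. The three pieces are evasive

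**Proposition 8.** *For each $i\in\{0,1,2\}$, the family $(X_i^t)_{t\ge1}$ is evasive.*

*Proof.* Drop the indices. Thus $X$ is the nerve of a cover $\{U_v\}$ of $M=\Gamma\backslash(Q\times D^{d+1})$. Number the factors $D$ by $0,\dots,d$.

Let $\Pi_j$ be the operator on $L^2(M)$ that averages over the unit ball in the $j$-th factor. These operators commute and fix constants. By (F3), each has norm at most some $\lambda\in(0,1)$ on mean-zero functions. This $\lambda$ does not depend on $t$, because $t$ only rescales the measure.

Let $\alpha:M\to X$ be given by a partition of unity. We construct a map $\beta:X\to M$ by induction on skeleta, sending each simplex $\tau_0\subset\dots\subset\tau_m$ of the barycentric subdivision into the convex set $\bigcap_{v\in\tau_0}U_v$.

Both the identity and $\alpha\beta$ send this simplex into the closed star of $\tau_0$. These stars are contractible, and they shrink when we pass to a face of the simplex. By the carrier lemma, $\mathrm{id}\simeq\alpha\beta$ through a homotopy whose tracks have diameter $O(1)$.

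Let $A\subset X$ be a subcomplex with $s=|X\setminus A|\le\mu|X|$, where $\mu$ will be chosen below. Let $U$ be the union of the balls $U_v$ over all vertices $v$ of simplices outside $A$. Then
$$\alpha(M\setminus U)\subset A.$$

**Step 1: a random homotopy.** Let $\Sigma$ be the barycentric subdivision of $X^{(d)}$. Colour each vertex of $\Sigma$ by the dimension of the simplex it represents. The vertices of any simplex of $\Sigma$ have distinct colours in $\{0,\dots,d\}$. Let $R$ be a large integer. In Steps 1 and 2, implied constants do not depend on $R$.

For each vertex $v$ of $\Sigma$, choose a lift $\beta_v$ of $\beta$ to $\widetilde M$ over the closed star of $v$. Its image has diameter $O(1)$. If $v$ has colour $j$, sample a random walk $\omega_v$ in the $j$-th factor:

- $\omega_v(0)$ is uniform in the unit ball about the $j$-th coordinate of $\beta_v(v)$;
- $\omega_v(n+1)$ is uniform in the unit ball about $\omega_v(n)$, for $0\le n<R$.

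The walks for different vertices are independent. Interpolate them by geodesics. For $x$ in the star of $v$, define $\gamma_{v,x}:[-1,R]\to D$ to be the geodesic from the $j$-th coordinate of $\beta_v(x)$ to $\omega_v(0)$, followed by $\omega_v$.

For a simplex $\sigma$ of $\Sigma$, choose a lift $\beta_\sigma$ of $\beta|_\sigma$. For each vertex $v\in\sigma$, there is a unique deck transformation $\ell_v$ with $\beta_\sigma=\ell_v\beta_v$ on $\sigma$. It acts by an isometry on each factor.

Given $x=\sum_{v\in\sigma}x_vv$ and $\theta\in[0,1]$, start from $\beta_\sigma(x)$. For each $v\in\sigma$, replace the coordinate numbered by the colour of $v$ with
$$\ell_v\,\gamma_{v,x}\big(-1+\theta x_v(R+1)\big).$$
Let $\Theta(x,\theta)$ be the projection of the resulting point to $M$.

This does not depend on the lift $\beta_\sigma$. It is compatible with faces, since a vertex with $x_v=0$ changes nothing. So $\Theta$ is a homotopy starting at $\beta|_{X^{(d)}}$, with tracks of length $O(R)$.

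**Step 2: a second-moment bound.** Let $p_\sigma$ be the probability that $\Theta(\sigma\times\{1\})$ meets $U$. Put $R'=R/(d+1)-2$. We claim that
$$\sum_\sigma p_\sigma^2\le O(1)\,(R+1)^{2d+2}\big(\lambda^{R'}+\sqrt\mu\big)^2\,s.\tag{1}$$

Fix $\sigma$. Define a random point $\xi\in\widetilde M$ with independent coordinates, as follows. In the colour of each $v\in\sigma$, its coordinate is $\ell_v\omega_v(0)$. In $Q$ and the remaining factors, its coordinate is uniform in the unit ball about the corresponding coordinate of a fixed point of $\beta_\sigma(\sigma)$.

For a tuple $\mathbf n=(n_v)_{v\in\sigma}$ of integers in $[0,R]$, obtain $\xi_{\mathbf n}$ from $\xi$ by replacing each $\omega_v(0)$ with $\omega_v(n_v)$.

Every $x\in\sigma$ has a barycentric coordinate at least $1/(d+1)$. Hence every point of $\Theta(\sigma\times\{1\})$ lies within a constant distance $c$ of the projection of some $\xi_{\mathbf n}$ with $\max_vn_v\ge R'$.

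Let $U^+$ be the $c$-neighbourhood of $U$. It has volume $O(s)$. Define
$$\Phi=\sum_{\substack{\mathbf n\in\{0,\dots,R\}^{d+1}\\ \max_j n_j\ge R'}}\Pi_0^{n_0}\cdots\Pi_d^{n_d}\,1_{U^+}.$$
A union bound gives $p_\sigma\le\mathbb E\,\Phi(\bar\xi)$, where $\bar\xi$ is the projection of $\xi$ to $M$.

By Lemma 6(a), the law of $\bar\xi$ has density $O(1)$. It is supported in a ball of radius $O(1)$ about a point of $\beta(\sigma)$. As $\sigma$ varies, these balls have bounded overlap. Therefore
$$\sum_\sigma p_\sigma^2\le\sum_\sigma\mathbb E\big[\Phi(\bar\xi)^2\big]=O(\|\Phi\|_2^2).$$

Split $1_{U^+}$ into its mean and a mean-zero part. This shows that each summand of $\Phi$ has norm at most
$$\Big(\lambda^{R'}+\sqrt{\operatorname{vol}U^+/\operatorname{vol}M}\Big)\sqrt{\operatorname{vol}U^+}.$$
Since $\operatorname{vol}M\asymp|X|$, inequality (1) follows.

**Step 3: all thin simplices escape at once.** The event that $\Theta(\sigma\times\{1\})$ meets $U$ depends only on the walks at the vertices of $\sigma$. So it is mutually independent of all but at most $\Delta$ of the other events, where $\Delta$ depends on neither $R$ nor $t$.

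Call $\sigma$ *thin* if $p_\sigma\le1/(4\Delta)$. By the Lovász local lemma [EL], there is a choice of walks for which no thin simplex meets $U$ at time $1$. Fix such a choice.

At most $16\Delta^2\sum_\sigma p_\sigma^2$ simplices are not thin. Delete from $X$ every simplex containing one of them, and call the resulting subcomplex $A_1$. By (1), if we choose first $R$ large and then $\mu$ small, we have
$$|X\setminus A_1|\le s/2 .$$

Put $F=\alpha\circ\Theta(\cdot,1):X^{(d)}\to X$. Then $F(A_1^{(d)})\subset A$.

Since $R$ is now fixed, the inclusion $X^{(d)}\to X$ is homotopic to $F$ with tracks of bounded diameter. Delete from $X$ the simplices within a suitable bounded distance of those outside $A$. This gives a subcomplex $A'\subset A$ with $|X\setminus A'|\le C_1s$ such that all tracks starting in $A'^{(d)}$ stay in $A$. Extend the homotopy, and hence $F$, to all of $X$.

**Step 4: iteration.** We prove by induction on $s$ that $A$ contains a subcomplex $B$ with $|X\setminus B|\le2C_1s$ and $(X,A,B)$ compressible. If $s=0$, take $B=X$.

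Otherwise, the induction hypothesis gives $B_1\subset A_1$ with $|X\setminus B_1|\le C_1s$ and $(X,A_1,B_1)$ compressible. Take $B=B_1\cap A'$, so that $|X\setminus B|\le 2C_1s$.

Let $f:(Z,Z_0)\to(X,B)$ be cellular, with $\dim Z\le d$. Since $B\subset A'$, we have $f\simeq Ff$ through maps $(Z,Z_0)\to(X,A)$. Since $B\subset B_1$, the map $f$ is homotopic rel $Z_0$ to a cellular map $f'$ into $A_1^{(d)}$. Hence $Ff\simeq Ff'$ rel $Z_0$, and $Ff'(Z)\subset A$. So $(X,A,B)$ is compressible. ∎

## 6. Proof of the theorem

By Proposition 8 and Lemma 2, the family $(X^t)$ is evasive. Subdivide $X^t$ and $T$ barycentrically. They become simplicial complexes, and the map of Lemma 7 induces a simplicial homotopy equivalence between them.

Since $\pi_1T$ is finite, Lemma 3 gives a bounded-degree evasive family of $d$-connected complexes $\widehat X^t$. They have $\asymp t^{14}$ cells, and all their maximal cells have dimension at least $d$.

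Let $Y^t$ be the $d$-skeleton of the barycentric subdivision of $\widehat X^t$. By Lemma 1, it is pure and satisfies (2)–(4). It has bounded degree and $\asymp t^{14}$ vertices. Since $t\ge1$ is an arbitrary real number, we can choose it so that (1) holds. ∎

## References

- [BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge, 2008.
- [BLM] M. Bafna, N. Lifshitz, D. Minzer, *Constant degree direct product testers with small soundness*, arXiv:2402.00850.
- [CL] M. Chapman, A. Lubotzky, *Stability of homomorphisms, coverings and cocycles II*, arXiv:2311.06706.
- [DD] Y. Dikstein, I. Dinur, *Coboundary and cosystolic expansion without dependence on dimension or degree*, arXiv:2304.01608.
- [DDL] Y. Dikstein, I. Dinur, A. Lubotzky, *Low acceptance agreement tests via bounded-degree symplectic HDXs*, FOCS 2024.
- [DLV] I. Dinur, T.-C. Lin, T. Vidick, *Expansion of high-dimensional cubical complexes with application to quantum locally testable codes*, FOCS 2024.
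- [DOV] Y. Dikstein, I. Oppenheim, I. Valentiner-Branth, *Polynomial swap coboundary expansion with applications to LTCs and PCPs*, arXiv:2611.16295.
- [EK] S. Evra, T. Kaufman, *Bounded degree cosystolic expanders of every dimension*, J. Amer. Math. Soc. 37 (2024).
- [EL] P. Erdős, L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, in *Infinite and Finite Sets*, 1975.
- [Gr] M. Gromov, *Singularities, expanders and topology of maps, Part 2*, Geom. Funct. Anal. 20 (2010).
- [HR] M. Hopkins, A. Ray, *A simple sub-polynomial degree coboundary expander*, arXiv:2605.22173.
- [KKL] T. Kaufman, D. Kazhdan, A. Lubotzky, *Isoperimetric inequalities for Ramanujan complexes and topological expanders*, Geom. Funct. Anal. 26 (2016).
- [KM] T. Kaufman, D. Mass, *Unique-neighbor-like expansion and group-independent cosystolic expansion*, arXiv:2211.09482.
- [Kn] M. Kneser, *Normalteiler ganzzahliger Spingruppen*, J. Reine Angew. Math. 311/312 (1979).
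- [KOW] T. Kaufman, I. Oppenheim, S. Weinberger, *Coboundary expansion of coset complexes*, arXiv:2411.02819.
- [LLR] A. Lubotzky, Z. Luria, R. Rosenthal, *Random Steiner systems and bounded degree coboundary expanders of every dimension*, Discrete Comput. Geom. 62 (2019).
- [LM] N. Linial, R. Meshulam, *Homological connectivity of random 2-complexes*, Combinatorica 26 (2006).
- [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
- [MP] J. P. May, K. Ponto, *More Concise Algebraic Topology*, Chicago, 2012.
- [OV] I. Oppenheim, I. Valentiner-Branth, *New cosystolic high-dimensional expanders from KMS groups*, arXiv:2504.05823.
- [PlR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
- [PrR] G. Prasad, A. Rapinchuk, *Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre*, arXiv:0809.1622.
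- [tD] T. tom Dieck, *Algebraic Topology*, EMS, 2008.
- [Vi] F. Vigolo, *Measure expanding actions, expanders and warped cones*, arXiv:1610.05837.
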